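# Rooted minors in near-linear time by local reductions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Korhonen, Pilipczuk and Stamoulis proved that Rooted Minor Containment, and hence Disjoint Paths, can be solved in almost-linear time for every fixed pattern. We give a short proof with the better running time $O(n+m\log^5 m)$. The algorithm is deterministic, returns a model, and has computable constants. It uses only graph searches, a bounded number of augmenting paths at a time, and brute force on subgraphs of bounded size. The same method decides unrooted minor containment in linear time.

## 1. Introduction

Let $X$ be a set of vertices of a graph $G$, called *roots*, and let $\delta\ge0$. An *$X$-pattern* is a simple graph $H$ together with pairwise disjoint sets $\pi(u)\subseteq X$ for $u\in V(H)$, at most $\delta$ of which are empty. A *model* of the pattern in $G$ is a family of disjoint, nonempty, connected *branch sets* $\eta(u)\subseteq V(G)$ such that

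- $\eta(u)\cap X=\pi(u)$ for every $u\in V(H)$, and
- an edge of $G$ joins $\eta(u)$ to $\eta(v)$ whenever $uv\in E(H)$.

The *$X$-folio* of $G$ is the set of $X$-patterns that have a model in $G$, taken up to isomorphism.

### Previous results

For fixed $|X|$ and $\delta$, Robertson and Seymour [RS95] computed the folio in cubic time. Kawarabayashi, Kobayashi and Reed [KKR12] improved this to quadratic time. Korhonen, Pilipczuk and Stamoulis [KPS24] obtained time $(n+m)^{1+o(1)}$ for graphs with $n$ vertices and $m$ edges. Theirs is the only proof of that bound known to us, and it is the algorithm used in recent work such as [HJ26].

Related subroutines have since become faster [Kor25a, Kor25b], and the dependence on the parameters has been improved [CGK+26]. Linear time was known for Disjoint Paths in planar and bounded-genus graphs [RRSS93, GKST25, COW26].

### What is new

**Theorem 1.** There is a deterministic algorithm that, given $G$, $X$ and $\delta$, computes the $X$-folio of $G$ and a model of each of its members in time $f(|X|,\delta)\cdot(n+m\log^5(m+2))$, where $f$ is computable.

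Taking $\delta=|V(H)|$ gives the main theorem of [KPS24] in full. The variant that asks only for $\pi(u)\subseteq\eta(u)$ follows by trying all ways to enlarge $\pi$.

Our main contribution is the proof. The proof in [KPS24] uses dynamic treewidth, an encoding of flat walls in monadic second-order logic, the Graph Minor Structure Theorem, almost-linear maximum flow, isolating cuts, mimicking networks, colour coding and recursive understanding. We need none of these. Apart from textbook facts, we quote two results: the irrelevant vertex theorem, which [KPS24] also quotes, and the Flat Wall Theorem, which we need with its known linear bound.

One further lemma gives the following result, which to our knowledge is also new.

**Theorem 2.** For fixed $h$, $|X|$ and $\delta$, the task of Theorem 1 can be solved in linear time on $K_h$-minor-free graphs. For fixed $H$, one can decide in time $O(n)$ whether a simple $n$-vertex graph has $H$ as a minor.

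By the Graph Minor Theorem [RS04], every minor-closed class can therefore be recognized in linear time.

### The idea

We repeatedly shrink $G$ without changing its folio. In each round we partition the edges into regions of small total boundary. Each region either has bounded size and no large clique minor, or contains a clique model with very large branch sets (Section 4).

A typical region of the first kind can be shrunk by brute force, without looking at the rest of the graph (Section 3). A clique model lies behind a small separator, and everything behind a suitably chosen separator can be replaced by a small clique. This takes time proportional to what is removed (Section 5). In both cases, a round removes an $\Omega(1/\log^2 m)$ fraction of the edges.

Shrinking by local rules goes back to [ACPS93], and divisions into regions to [Fre87]. Other borrowed ideas are credited where they are used.

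## 2. Preliminaries

Graphs may have parallel edges but no loops. They are stored on a word RAM as doubly linked adjacency lists with degree counters. Logarithms are to base 2. We write $N(C)$ for the set of vertices outside $C$ with a neighbour in $C$. A *$K_h$-model* is a family of $h$ disjoint, connected, pairwise adjacent vertex sets.

Put $k=|X|$. Constants, including those in $O(\cdot)$, are computable from $k$, $\delta$ and a parameter $h$. Sections 3 and 4 apply to any $h$, and Section 5 fixes its value.

A *region* is a nonempty set $F\subseteq E(G)$. We also view it as the subgraph formed by these edges and their ends; $|F|$ always counts edges. Its *boundary* $\partial F$ consists of the vertices of $F$ that are roots or are incident with an edge outside $F$.

### Replacement

Two graphs are *$B$-equivalent* if they have the same $B$-folio. They are then $B'$-equivalent for every $B'\subseteq B$. The next lemma is standard.

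**Lemma 3.** Let $G=G_0\cup R$ and $G'=G_0\cup R'$, where $X\subseteq V(G_0)$ and $V(G_0)\cap V(R)=V(G_0)\cap V(R')=B$. If $R$ and $R'$ are $B$-equivalent, then $G$ and $G'$ are $X$-equivalent.

*Proof.* Let $\eta$ be a model of an $X$-pattern in $G'$. Consider the components of all the graphs $R'[\eta(u)\cap V(R')]$. A component that misses $B$ is a whole branch set without a root, so there are at most $\delta$ such components. Hence the components form a model in $R'$ of a $B$-pattern $J$, which has an edge for every pair of components adjacent in $R'$.

Replace the components by the branch sets of a model of $J$ in $R$. The new sets are disjoint and connected, contain the same vertices of $B$, and have all the old adjacencies. The result is a model of the original pattern in $G$. The converse is symmetric. ∎

We store a model as a labelling of the vertices. The proof then *lifts* a model from $G'$ to $G$ in time linear in the sizes of $R$ and $R'$, plus the time needed to find a model of $J$ in $R$.

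### The two quoted theorems

Take the grid with $t+1$ rows of $2t+2$ vertices, where $t\ge2$. Delete the vertical edges $(x,y)(x,y+1)$ with $x+y$ odd, and then the vertices of degree one. A *wall of height $t$* is a subdivision $W$ of this graph. It has $t+1$ disjoint rows and $t+1$ disjoint zigzag columns. Any $t'+1$ consecutive rows and $t'+1$ consecutive columns determine a *subwall* of height $t'$.

The *perimeter* $D$ of $W$ is its outer cycle. The *corners* $c_1,c_2,c_3,c_4$, in cyclic order, are the ends of the top and bottom rows. If $W\subseteq G$, the *compass* of $W$ is the subgraph induced by $D$ together with the component of $G-D$ that contains the connected graph $W-D$. The wall is *flat* if its compass has no *cross*, meaning a $c_1$–$c_3$ path and a $c_2$–$c_4$ path that are disjoint.

**Theorem A (Flat Wall Theorem with a linear bound).** For every $h$ there are computable constants $a$ and $\lambda$ with the following property. If $G$ is $K_h$-minor-free and has treewidth greater than $\lambda t$, where $t\ge2$, then $G-A$ has a flat wall of height $t$ for some set $A$ of at most $a$ vertices.

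This is contained in [GT13, Theorem 1], with the same definition of flatness. A proof with explicit constants that avoids the Structure Theorem combines [KK20] and [KTW18]; see [SST24, Theorem 8], whose notion of flatness implies ours.

**Theorem B (irrelevant vertex; [RS95, (10.2) and (10.3)], [RS12]).** There are a computable function $\rho(z,\delta)\ge2$ and an algorithm with the following property. Let $Z\subseteq V(G)$ with $|Z|\le z$. Let $W$ be a flat wall of height $\rho(z,\delta)$ in $G-Z$, with compass $K$. Given only $z,\delta,Z,W,K$ and the edges between $K$ and $Z$, the algorithm returns a vertex $v$ of $W$ such that $G-v$ is $Z$-equivalent to $G$.

We need no bound on the running time of this algorithm. We do need that it ignores the rest of $G$, so we recall how the cited statements give this. Robertson and Seymour take a rural division of $K$ into flaps with at most three attachments each; it exists because $K$ has no cross. Each flap is extended by edges to $Z$, labelled by its folio, and anchored at a vertex of $W$. A subwall is *$j$-homogeneous* if every label of an internal flap anchored in it occurs in this way in each of its subwalls of height $j$.

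Statement (10.2) gives a function $g$ such that a middle vertex of *any* $j$-homogeneous subwall of height $g(j)$ is irrelevant. Statement (10.3) says that a wall of height $\rho$ has such a subwall for some $j$. All these objects are defined from the data listed in Theorem B, so exhaustive search finds $v$.

Edges inside $Z$ can be set aside by Lemma 3. The folios of [RS95] also bound the number of edges of a pattern, so one applies their statements with detail $(z+\delta)^2$. Computability is discussed at the end of [RS95]; see also [KW10, CGK+26].

We also need a well-known property of subwalls.

**Lemma 4.** Let $W$ be a flat wall in $G$. Every subwall that avoids the perimeter of $W$ is flat, and disjoint such subwalls have disjoint compasses.

*Proof.* Let $K$ be the compass of $W$. Let $W'$ be such a subwall, with perimeter $D'$, compass $K'$ and corners $c'_i$. Let $Q_i$ be the path that follows the row of $c'_i$ outwards to the side of $W$ and then follows that side to $c_i$. These four paths are disjoint and meet $W'$ only in their first vertices.

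We claim that $V(K')\cap V(W)=V(W')$. Otherwise some path $P$ in $G-D'$ leads from $W'-D'$ to $W-W'$. Stop $P$ at its first vertex in $W-W'$, so that $P\subseteq K$. Since $W-W'$ is connected, we can extend $P$ within it until it first meets some $Q_i$, say $Q_1$.

Join $c_2$ to $c_4$ by $Q_2$, the arc of $D'$ through $c'_1$, and $Q_4$. Join $c_1$ to $c_3$ by going along $Q_1$, back along $P$, through $W'-D'$ to the interior of the other arc of $D'$, and then to $c'_3$ and along $Q_3$. This gives a cross in $K$, and the contradiction proves the claim.

By the claim, $K'\subseteq K$, and the paths $Q_i$ would extend a cross in $K'$ to a cross in $K$. So $W'$ is flat.

Finally, let $W''$ be another such subwall, disjoint from $W'$, with compass $K''$. By the claim, the connected graph $K''$ avoids $D'$. If it met $K'$, it would lie inside $K'$, and the claim would fail for $W'$. ∎

## 3. Minor-free regions can be shrunk locally

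Let $a$ be as in Theorem A, and put $\rho=\rho(k+a,\delta)$. Call a region $F$ *reducible* if one of the following holds.

- **(R1)** Some graph with fewer edges than $F$ is $\partial F$-equivalent to $F$.
- **(R2)** For some set $A$ of at most $a$ vertices, $F-A$ has a flat wall of height $\rho$ whose compass avoids $\partial F$.

In either case, we can decrease the number of edges of $G$ and preserve its $X$-folio.

In case (R1), replace $F$ by the smaller graph, using Lemma 3.

In case (R2), the compass $K$ contains no root, and every edge of $G$ incident with $K$ belongs to $F$. The wall therefore has the same compass in $G-(X\cup A)$ and is flat there. Delete the vertex given by Theorem B for $Z=X\cup A$.

Testing reducibility and performing the reduction take time bounded by a computable function of $|F|$ and the parameters. For (R1), it suffices to try graphs with at most $\delta$ isolated vertices outside $\partial F$.

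The next lemma adapts the counting argument behind linear kernels for bidimensional problems [BFL+16, FLST10].

**Lemma 5.** There is a constant $c\geq 1$ such that every $K_h$-minor-free region $F_0$ with $|F_0|>c\,(|\partial F_0|+1)$ contains a reducible region.

*Proof.* Suppose that $F_0$ is $K_h$-minor-free and that no region $F\subseteq F_0$ is reducible. We bound the size of every region $F\subseteq F_0$ in terms of its boundary.

*Step 1: if $|\partial F|\le b$, where $b\ge1$, then $F$ has treewidth $O(\sqrt b)$.*

Let $q=\lceil\sqrt{b+1}\,\rceil$ and $t=q(\rho+1)+1$. If the treewidth exceeds $\lambda t$, Theorem A gives a flat wall of height $t$ in $F-A$, with $|A|\le a$. This wall has $q^2>b$ disjoint subwalls of height $\rho$ that avoid its perimeter. By Lemma 4, they are flat and have disjoint compasses. One compass avoids $\partial F$, so (R2) holds, a contradiction.

Branchwidth is at most treewidth plus one. So there is a constant $w\ge1$ such that every such $F$ has a *splitting tree* of the following kind. Its nodes are regions, its root is $F$, and its leaves are single edges. Every other node is the disjoint union of its two children. Each node shares at most $w\sqrt b$ vertices with the rest of $F$.

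Put $b_0=(12w)^2$.

*Step 2: there is a constant $M$ such that $|\partial F|\le3b_0$ implies $|F|\le M$.*

Every node of the splitting tree has at most $3b_0+w\sqrt{3b_0}$ boundary vertices. Number them arbitrarily. The *type* of the node is the size of its boundary together with its folio under this numbering. The number of possible types is at most a constant $\tau$.

Two nodes of the same type have the same number of edges, since otherwise the larger one satisfies (R1). Sizes strictly decrease from the root to a leaf. Hence the tree has depth less than $\tau$, and we may take $M=2^\tau$.

*Step 3: if $|\partial F|\le b$ for a real number $b\ge b_0$, then $|F|\le M\varphi(b)$, where $\varphi(b)=b-6w\sqrt b$.*

On $[b_0,\infty)$, the function $\varphi$ is increasing and at least 1. We use induction on $|F|$. By Step 2 and monotonicity, we may assume that $b=|\partial F|>3b_0$.

Assign each boundary vertex to one incident edge of $F$. The weight of a node is the number of vertices assigned to its edges. The root has weight $b$, and each leaf has weight at most 2. Descend from the root, always to the heavier child, until the weight is at most $2b/3$. We reach a node $F_1$ of weight $\alpha b$, where $\frac13\le\alpha\le\frac23$. With $F_2=F\setminus F_1$, we have
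$$|\partial F_1|\le b_1:=\alpha b+w\sqrt b,\qquad |\partial F_2|\le b_2:=(1-\alpha)b+w\sqrt b.$$
Both $b_i$ are at least $b_0$, and $\sqrt\alpha+\sqrt{1-\alpha}\ge\frac43$. By induction,
$$\frac{|F|}{M}\le\varphi(b_1)+\varphi(b_2)\le b+2w\sqrt b-8w\sqrt b=\varphi(b).$$

Thus $|F_0|\le M\max(b_0,|\partial F_0|)$, and $c=Mb_0$ works. ∎

## 4. Dividing the graph

We modify the separator procedures of Alon, Seymour and Thomas [AST90] and of Plotkin, Rao and Smith [PRS94] by padding every branch set. Padding makes the procedure fast, and it makes any clique model found large enough to be useful.

**Lemma 6.** Given a region $F$ with $x\ge2$ edges, we can find one of the following in time $O(x\log^2x)$:

1. a $K_h$-model in $F$ whose branch sets each have at least $x/\log^2x$ vertices;
2. a partition of $F$ into two regions, each with at most $2x/3$ edges, that share $O(x/\log^2x)$ vertices.

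*Proof.* Work in the graph $F$, which has at most $2x$ vertices. Let $s=\lceil x/\log^2x\rceil$. Call a vertex set *big* if it is incident with more than $x/2$ edges. We find either the model or a small set $Z$ such that $F-Z$ has no big component.

If $F$ has no big component, take $Z=\emptyset$. Otherwise, maintain a big connected set $U$, a vertex set $S$, and a clique model $\mathcal M$ disjoint from $U$, such that

- $N(U)\subseteq S\cup\bigcup\mathcal M$, and
- each member of $\mathcal M$ has between $s$ and $3hs$ vertices and has a neighbour in $U$.

Initially $U$ is the big component, and $S$ and $\mathcal M$ are empty. In each iteration, run breadth-first search in $F[U]$ from any vertex, and choose $T\subseteq U$ by the first applicable rule.

- **(a)** If $|U|<s$, let $T=U$.
- **(b)** If there are at least $3s$ layers, let $T$ be the smallest of the layers numbered $s+1,\dots,2s$, counting from 1. Then $|T|\le2x/s$. Add $T$ to $S$.
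- **(c)** Otherwise, choose a neighbour in $U$ of each member of $\mathcal M$. Let $T$ consist of the starting vertex and the search-tree paths to these neighbours. If $|T|<s$, enlarge it to a connected subset of $U$ of size $s$. Then $s\le|T|\le3hs$. Add $T$ to $\mathcal M$ as a new branch set. If now $|\mathcal M|=h$, return $\mathcal M$.

If $F[U\setminus T]$ has a big component, make it the new $U$, discard the members of $\mathcal M$ with no neighbour in it, and repeat. The invariants are preserved.

Otherwise stop with $Z=N(U)\cup T$. No component of $F-Z$ inside $U$ is big. No component outside $U$ is big either, because it is incident with none of the edges incident with $U$.

Each repetition shrinks $U$ by at least $s$ vertices. In case (b), this holds because the new $U$ misses either the first $s$ layers or the layers $2s+1,\dots,3s$. So there are $O(\log^2x)$ iterations, each taking time $O(x)$, and
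$$|Z|\le(2x/s)^2+3h^2s=O(x/\log^2x).$$

Now partition $F$ into classes: one for each component of $F-Z$, holding its incident edges, and one for each edge inside $Z$. Every class has at most $x/2$ edges. Take a single class with at least $x/3$ edges if there is one. Otherwise, collect classes until they first hold at least $x/3$ edges. This set and its complement each have at most $2x/3$ edges, and they share only vertices of $Z$. ∎

The *cost* of a partition of $E(G)$ into regions is $\sum_F(|\partial F|+1)$.

**Lemma 7.** For every $\varepsilon>0$ there is an integer $r\ge2$, computable from $\varepsilon$ and the parameters, with the following property. If $G$ has $m\ge2^r$ edges, then in time $O_r(m\log^3m)$ we can find a partition of cost at most $\varepsilon m$ in which every region $F$ is of one of two kinds:

- *light*: $|F|\le r$ and $F$ is $K_h$-minor-free;
- *heavy*: $F$ comes with a $K_h$-model whose branch sets each have at least $|F|/\log^2m$ vertices.

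*Proof.* Start with the single region $E(G)$. Apply Lemma 6 to each region with more than $r$ edges. If it returns a model, the region is heavy. Otherwise split the region and continue with both parts. There are $O(\log m)$ levels, each taking time $O(m\log^2m)$.

Test each region with at most $r$ edges for a $K_h$-model by brute force. If it has one, it is heavy, since $r\le\log^2m$. Otherwise it is light.

The initial cost is at most $k+1$. Splitting a region of size $x$ into parts that share $z$ vertices adds at most $2z+1=O(x/\log^2x)$ to the cost. Charge this equally to its $x$ edges. The split regions that contain a given edge have sizes greater than $r$, and successive sizes differ by a factor of at least $3/2$. So each edge is charged
$$O\Big(\sum_{i\ge0}\frac1{(\log r+i\log\frac32)^2}\Big)=O\Big(\frac1{\log r}\Big),$$
with a constant independent of $r$. Choose $r$ so that this is at most $\varepsilon/2$ and $k+1\le\varepsilon2^r/2$. ∎

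## 5. Removing clique models

In Sections 5 and 6, let
$$h=(k+2)^2+2\delta.$$
A *pocket* is a set $C\subseteq V(G)\setminus X$ with $|N(C)|\le k$. Its *volume* is $\operatorname{vol}(C)=\sum_{v\in C}(1+\deg v)$. Let $F_C$ be the set of edges incident with $C$. Note that $V(G)\setminus X$ is always a pocket.

### Finding a pocket

The next lemma is the local cut search of Chechik, Hansen, Italiano, Loitzenbauer and Parotsidis [CHI+17], applied to vertex cuts.

**Lemma 8.** Given a nonempty vertex set $T$ as a list and an integer $\nu\ge1$, we can do one of the following in time $O(\nu)$:

- find a pocket of volume $O(\nu)$ that contains $T$;
- conclude that no pocket of volume at most $\nu$ contains $T$.

*Proof.* Put $\mu=(k+2)\nu$ and $\ell=(2k+1)(\mu+1)$. Define a digraph with a source $\sigma$ and two nodes $v^-,v^+$ for each vertex $v$. Its arcs are:

- one arc $v^-v^+$ for each vertex $v$;
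- $k+1$ copies of each of $u^+v^-$ and $v^+u^-$ for each edge $uv$;
- $k+1$ copies of $\sigma t^+$ for each $t\in T$;
- $\ell$ loops at $x^+$ for each $x\in X$.

Arcs are generated only when a search scans them.

Let $L$ be a set of nodes containing $\sigma$. Reversing a path from $\sigma$ to a node $y$ lowers the number of arcs leaving $L$ by one if $y\notin L$, and leaves it unchanged if $y\in L$. It does not increase the sum of the out-degrees of the nodes in $L$. It does not decrease the out-degree of any node other than $\sigma$.

The procedure $\mathrm{Search}(j)$ runs a graph search from $\sigma$. If the search ends after scanning fewer than $\ell$ arcs, the procedure succeeds and returns the set of nodes reached. Otherwise it stops after $\ell$ arcs. View these arcs as a tree rooted at $\sigma$, in which an arc to an already visited node leads to a new leaf. Cut the Euler tour of this tree into $2k+1$ segments of $2(\mu+1)$ steps each.

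If $j>0$, do the following for each segment: reverse the tree path from $\sigma$ to the top node of the segment, call $\mathrm{Search}(j-1)$, and undo the reversal. Return the set found by any successful call. Fail if there is none, or if $j=0$.

We run $\mathrm{Search}(k)$, which takes time $O(\nu)$.

*Suppose it returns $L$.* No arc leaves $L$ after at most $k$ reversals, so at most $k$ arcs left it originally. Let $C=\{v:v^+\in L\}$. The search scanned fewer than $\ell$ arcs, so $\operatorname{vol}(C)=O(\nu)$, and the loops force $C\cap X=\emptyset$. No bundle of $k+1$ parallel arcs leaves $L$. Hence $T\subseteq C$, and the arc $v^-v^+$ leaves $L$ for every $v\in N(C)$. So $C$ is a pocket as required.

*Suppose a pocket $C\supseteq T$ has volume at most $\nu$.* The set
$$L=\{\sigma\}\cup\{v^+:v\in C\}\cup\{v^-:v\in C\cup N(C)\}$$
has at most $k$ leaving arcs, and its out-degrees sum to at most $\mu$. We show by induction that $\mathrm{Search}(j)$ succeeds whenever at most $j\le k$ arcs currently leave $L$.

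We may assume that it scans $\ell$ arcs. Each arc lies in at most two segments, so some segment contains no arc leaving $L$. That segment covers a subtree with at least $\mu+1$ arcs. Its top node is outside $L$, since otherwise all these arcs would have their tails in $L$. Thus $j\ge1$, and after reversing the path to that node, at most $j-1$ arcs leave $L$. The corresponding call succeeds by induction. ∎

### Making a pocket replaceable

Let $\Gamma_B$ be the complete graph on a set $B$ and $\delta$ new vertices. Every $B$-pattern has a model in $\Gamma_B$. We also regard $\Gamma_B$ as a $B$-pattern, with $\pi(v)=\{v\}$ for $v\in B$. If a graph has a model of $\Gamma_B$, then composition gives a model of every $B$-pattern in it. Such a graph is therefore $B$-equivalent to $\Gamma_B$.

The next lemma is a constructive form of the clique lemma of Robertson and Seymour [RS95, (5.3)]. A different linear-time version appears in [KPS24].

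**Lemma 9.** Suppose we are given a $K_h$-model and a pocket $C_0$ that contains one of its branch sets. In time $O(\operatorname{vol}(C_0))$, we can find a connected pocket $C\subseteq C_0$ that contains at least $2(k+\delta)+2$ branch sets, together with a model of $\Gamma_{N(C)}$ in $F_C$.

*Proof.* Put $Y=N(C_0)$. The branch sets are connected and pairwise adjacent, so every branch set that avoids $Y$ lies in $C_0$. Call these branch sets *live*; there are at least $h-k$ of them. We will kill at most $0+1+\dots+k\le k^2$ of them, so at least $3k+2\delta+4$ always remain live.

Work in the graph $F_{C_0}$. At the start of stage $j=0,1,\dots$, we have disjoint paths $P_1,\dots,P_j$ starting in $Y$. Each meets the live sets only in its last vertex, and these last vertices lie in distinct live sets $B_1,\dots,B_j$. A stage has two steps.

1. Choose $j$ further live sets $B'_1,\dots,B'_j$. Extend each $P_i$ inside $B_i$, and then by one edge into $B'_i$. Kill $B_1,\dots,B_j$. The paths again have the stated properties, and $P_i$ is the only path that meets $B_i$.
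2. In an auxiliary copy of the graph, contract each live set to a single *terminal*. By augmenting paths, find either $j+1$ disjoint paths from $Y$ to the terminals, or a set $S$ of at most $j$ vertices that meets all such paths. In the first case, stop each new path at its first terminal and use these paths for stage $j+1$.

Since $|Y|\le k$, the second case occurs at some stage $j\le k$. Then $S$ consists of exactly one vertex $s_i$ from each $P_i$.

We claim that no $s_i$ is a terminal. Suppose $s_i$ is one. Then $S$ avoids the rest of $P_i$. It also avoids $B_i$, which no other path meets. But $B_i$ is connected and adjacent to every terminal, and some terminal is not in $S$. So a path from $Y$ along $P_i$ and through $B_i$ reaches a terminal while avoiding $S$, a contradiction.

Thus $S$ is a set of original vertices, disjoint from the live sets. Let $C$ be the component of $F_{C_0}-S$ that contains all the live sets. It avoids $Y$, so $C\subseteq C_0$, and its neighbourhood in $G$ lies in $S$. The part of $P_i$ after $s_i$ lies in $C$. Hence $N(C)=S$, and $C$ is a pocket.

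For each $i$, take $B'_i$ together with the part of $P_i$ from $s_i$ onwards. These $j$ sets and any $\delta$ other live sets form a model of $\Gamma_S$ in $F_C$. ∎

### Removing many models in one pass

**Lemma 10.** Let $F_1,\dots,F_p$ be edge-disjoint regions. Suppose each $F_i$ comes with a $K_h$-model whose branch sets each have at least $s_i$ vertices. In time $O(n+m)$, we can decrease the number of edges of $G$ by at least $\frac12\sum_i s_i$ while preserving its $X$-folio.

*Proof.* To *collapse* a pocket $C$ given by Lemma 9, delete $C$ and add $\Gamma_{N(C)}$. This preserves the folio by Lemma 3. Since $C$ contains $2(k+\delta)+2$ pairwise adjacent branch sets, the number of added edges is at most $\binom{k+\delta}2\le|F_C|/2$.

A collapse affects other clique models in a simple way. Suppose no branch set of some clique model lies entirely in $C$. Then the sets $B\setminus C$, taken over its branch sets $B$, form a clique model in the new graph. Indeed, $N(C)$ is now a clique, so any path through $C$ can be shortcut. Also, if two branch sets were joined by an edge of $F_C$, then both meet $N(C)$, so they remain adjacent.

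Process the given models one at a time. When the turn of a model comes, remove the deleted vertices from its branch sets, in time $O(|F_i|)$. If some branch set has become empty, skip the model. Otherwise, by the previous paragraph, it is a $K_h$-model in the current graph.

In that case, for $\nu=1,2,4,\dots$, run Lemma 8 on each of its branch sets, until some call returns a pocket $C_0$. This must happen, because $h>k$ and so the pocket $V(G)\setminus X$ contains a branch set. Apply Lemma 9 to $C_0$, and collapse the resulting pocket $C$.

These steps take time $O(\nu)$, for the final value of $\nu$. The pocket $C$ contains a branch set, and either $\nu=1$ or all calls with $\nu/2$ failed. Hence
$$\nu/2<\operatorname{vol}(C)\le4|F_C|.$$
So the time is $O(|F_C|)$, while the graph loses at least $|F_C|/2$ edges. The total time is therefore linear.

At the end, each given model has lost an entire branch set, whether or not it was skipped. In $F_i$, that branch set was incident with at least $s_i$ edges: those of a spanning tree, and one leading to another branch set. Thus at least $\sum_i s_i$ edges were deleted. The number of edges added is at most half the number deleted. ∎

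## 6. Proof of Theorem 1

Take $c$ from Lemma 5, and take $r$ from Lemma 7 with $\varepsilon=1/(4c)$.

At the start, and after each round, delete all but at most $\delta$ of the isolated non-root vertices, keeping $\delta$ if there are that many. This preserves the folio, because a model uses at most $\delta$ such vertices. It also keeps $n=O(m+1)$.

While the current number $m$ of edges is at least $2^r$, perform a *round*. Compute the partition of Lemma 7, and distinguish two cases.

**Case 1: the heavy regions hold at least $m/2$ edges.** Apply Lemma 10 to them. The graph loses at least $m/(4\log^2m)$ edges.

**Case 2: the light regions hold more than $m/2$ edges.** The regions with $|F|\le c(|\partial F|+1)$ hold at most $c\varepsilon m=m/4$ edges in total. So at least $m/(4r)$ light regions satisfy $|F|>c(|\partial F|+1)$.

Process these regions in turn. By Lemma 5, each contains a reducible region. Find one by brute force and reduce it, in constant time. A reduction leaves the other regions intact and does not enlarge their boundaries, so Lemma 5 still applies to them. The graph loses at least $m/(4r)\ge m/(4\log^2m)$ edges.

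**Running time.** A round takes time $O(m\log^3m)$, and $O(\log^2m)$ rounds halve the number of edges. Summing over the halvings gives total time $O(n+m\log^5(m+2))$ in terms of the input graph.

**Output.** The final graph has bounded size and the same $X$-folio as the input. Compute its folio and models by brute force. Then undo the operations in reverse order, lifting the models as we go.

- A vertex deletion needs no lifting.
- A replacement of type (R1) involves graphs of bounded size, so Lemma 3 lifts through it in constant time.
- For a collapse, we keep the model of $\Gamma_{N(C)}$ from Lemma 9. It yields a model in $F_C$ of any required pattern, so Lemma 3 lifts through the collapse in time $O(|F_C|)$.

Thus lifting takes no longer than the reductions did, up to a constant factor. Every step is deterministic, and every constant is computable from $k$ and $\delta$. ∎

## 7. Linear time: proof of Theorem 2

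This section is not needed for Theorem 1. Here $h$ is again arbitrary. We replace Lemma 7 by a faster division for minor-free graphs. It combines the star contractions of [CHW08] with the grouping of parts that have equal neighbourhoods, as in [RW09].

**Lemma 11.** For every $\varepsilon>0$ there is a computable $r$ with the following property. If $G$ is $K_h$-minor-free and has $m\ge r$ edges, then in time $O_\varepsilon(n+m)$ we can find a partition of cost at most $\varepsilon m$ into regions with at most $r$ edges each.

*Proof.* By Mader's theorem [Mad67], simple $K_h$-minor-free graphs are $d$-degenerate for a computable $d=d(h)\geq 1$. Such a graph on $y$ vertices has at most $dy$ edges and at most $2^dy+1$ cliques. Its edges can be split in linear time into $d$ forests, and hence into $2d$ star forests.

Let $\Delta\ge2$ be an integer to be chosen later. Set aside the at most $2m/\Delta$ vertices of degree greater than $\Delta$. Partition the other vertices into connected *clusters*, initially singletons. Repeat the following step $\lceil2d\ln\Delta\rceil$ times. Form the simple graph of adjacencies between clusters, weighting each edge by the number of edges it represents. Split it into $2d$ star forests, and merge each star of the heaviest forest into one cluster.

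Each step multiplies the number of edges between clusters by at most $1-1/(2d)$. It raises the maximum cluster size from $x$ to at most $x(1+\Delta x)$. At the end, the clusters have bounded size, and at most $m/\Delta$ edges join different clusters.

Let $S$ consist of the roots, the vertices set aside, and one end of each edge between clusters. Then $|S|\le k+3m/\Delta$. Each component of $G-S$ is incident with at most $p$ edges, for some $p=p(d,\Delta)\ge2$.

A *bridge* is either a single edge inside $S$, or the nonempty set of edges incident with one component of $G-S$. Its *attachment set* is its set of vertices in $S$. Let $\mathcal A$ be the family of distinct attachment sets. We claim that
$$\sum_{A\in\mathcal A}(|A|+1)\le\beta(|S|+1),$$
where $\beta$ depends only on $d$.

Choose one bridge for each $A\in\mathcal A$. Build a simple minor $J$ of $G$ on the vertex set $S$, starting from $G[S]$. Go through the chosen bridges. Whenever the attachment set is not yet a clique of $J$, contract a path through the bridge to add one missing edge. This happens at most $d|S|$ times, and all the other attachment sets are cliques of the final $J$. Hence $|\mathcal A|\le(d+2^d)|S|+1$. Contracting each chosen component to a single vertex instead shows that $\sum_A|A|\le d(|S|+|\mathcal A|)+2|\mathcal A|$. This proves the claim.

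Group the bridges by attachment set, using radix sort. Put $q=\Delta(p+1)$. Pack the bridges of each group greedily into regions with between $q$ and $q+p$ edges, leaving at most one smaller region per group.

The boundary of each region lies in its attachment set, which has at most $p$ vertices. So the full regions cost at most $(p+1)m/q=m/\Delta$ in total. By the claim, the smaller regions cost at most $\beta(k+1+3m/\Delta)$. Choose $\Delta\ge2(1+3\beta)/\varepsilon$, and then $r\ge\max\{q+p,\ 2\beta(k+1)/\varepsilon\}$. ∎

*Proof of Theorem 2.* We may assume $\delta\ge h$. The folio then determines whether $K_h$ is a minor, so all reductions preserve $K_h$-minor-freeness.

Run the algorithm of Section 6 with Lemma 11 in place of Lemma 7, renumbering the vertices in each round. All regions are light. By Case 2, each round takes linear time and removes at least $m/(4r)$ edges. The total time, including lifting, is a geometric sum and hence linear.

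To test whether $H$ is a minor of an arbitrary simple graph $G$, put $X=\emptyset$ and $h=\delta=|V(H)|$. If $G$ has more than $dn$ edges, answer yes. Otherwise run the algorithm just described.

If a round cannot be carried out within its time bound, or removes too few edges, then the current graph has a $K_h$ minor. Our reductions preserve the folio in every graph, so $G$ also has a $K_h$ minor, and we answer yes. Otherwise we obtain the folio of $G$, which gives the answer. ∎
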